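\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,esint,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\AVR}{AVR}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathrm{R}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{On the Ricci pinching problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 4$ we construct a complete non-compact manifold with positive, uniformly pinched Ricci curvature, bounded curvature and positive asymptotic volume ratio. The Hamilton-Lott conjecture therefore does not extend to Ricci-pinched manifolds of any higher dimension, which answers a question of Ni. We also construct Ricci-pinched manifolds that are flat outside a compact set without being Ricci-flat. In the other direction, we prove that a complete Ricci-pinched manifold with positive asymptotic volume ratio is Ricci-flat if its pinching constant exceeds $\frac{1}{2(n-1)}$. In dimension four, non-compactness can replace the volume assumption.
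\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
In this paper we study smooth, complete, connected Riemannian manifolds $(M^n,g)$ which are \emph{Ricci-pinched}: for some constant $\ep>0$,
\begin{equation}\label{pinch}
\Ric(g)\geq \ep\,\R_g\,g\geq 0,
\end{equation}
where $\R_g$ is the scalar curvature. For $n=3$, the Hamilton-Lott conjecture asserts that such a manifold is compact or flat. It was proved by Lott \cite{Lott}, Deruelle-Schulze-Simon \cite{DSS-3d} and Lee-Topping \cite{LT}. Ni \cite[Remark 3.1]{Ni-anc}, \cite[Problem 1.3]{Ni-prob} asked whether, in every dimension, \eqref{pinch} forces $(M,g)$ to be compact or Ricci-flat. A weaker form of his question asks for compactness when $\Ric(g)>0$.

Affirmative answers are known under additional hypotheses. Deruelle-Schulze-Simon \cite[Theorem 1.3]{DSS} showed that a PIC1 pinched manifold is Euclidean if its asymptotic volume ratio $\AVR(g):=\lim_{r\to\infty}r^{-n}\vol_gB_g(p,r)$ is positive. They also raised the question for manifolds that are only Ricci-pinched. Deruelle-Lee-Schulze-Simon-Topping \cite{DLSST} then proved that every PIC1 pinched manifold is flat or compact. Ni's question was settled for locally conformally flat manifolds by Cheng \cite{Cheng}, and for K\"ahler manifolds by Deng-Ji \cite{DJ}; see also Liu-Ni \cite{LN}.

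Our first result answers both forms of the question negatively in all dimensions $n\geq4$, even under the non-collapsing assumption of \cite{DSS}.

\begin{theo}\label{main-I}
For every $n\geq 4$ there are $\ep>0$ and a smooth, complete, connected, non-compact manifold $(M^n,g)$ with bounded curvature such that
\begin{equation*}
\Ric(g)\geq \ep\,\R_g\,g>0\quad\text{and}\quad \AVR(g)>0.
\end{equation*}
\end{theo}

Flatness near infinity does not restore rigidity either.

\begin{theo}\label{main-II}
For every $n\geq4$ there are $\ep,D>0$ and a smooth, complete, connected manifold $(M^n,g)$ with the following properties:
\begin{enumerate}
\item (Pinching) $\Ric(g)\geq\ep\,\R_g\,g\geq0$ and $|\Rm(g)|_g\leq D\,\R_g$ on $M$.
\item (Non-triviality) $\Ric(g)>0$ at some point.
\item (Flat end) The complement of a compact set is isometric to the product of a flat torus $T^{n-4}$ with the exterior of a ball in $\RR^4/\Gamma$, where $\Gamma\subset SO(4)$ is finite and acts freely on $S^3$.
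\end{enumerate}
\end{theo}

By \cite[Theorem 1.2]{DSS}, a uniformly Ricci-pinched immortal Ricci flow with $|\Rm|\leq D_0/t$, $|\Rm|\leq D_1\R$ and $\AVR>0$ is Euclidean. The case $n=4$ of Theorem \ref{main-II} shows that this statement has no analogue for a single metric.

Rigidity does hold, with no assumption on the Weyl tensor, once $\ep$ is large enough to make the Schouten tensor pinched.

\begin{theo}\label{main-III}
For every $n\geq4$ there is $\ep_n<\frac1n$ with the following property. Let $(M^n,g)$ be a smooth, complete, connected manifold satisfying \eqref{pinch} with $\ep>\frac{1}{2(n-1)}$. Assume one of the following:
\begin{equation*}
\mathrm{(i)}\ \ n=4,\qquad\quad \mathrm{(ii)}\ \ \AVR(g)>0,\qquad\quad \mathrm{(iii)}\ \ \ep\geq\ep_n.
\end{equation*}
Then $(M,g)$ is compact or Ricci-flat.
\end{theo}

The constants $\ep$ in Theorems \ref{main-I} and \ref{main-II} are not explicit. We do not know whether $\frac1{2(n-1)}$ is optimal in Theorem \ref{main-III}, or whether the alternatives (ii) and (iii) can be dropped for $n\geq5$.

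The examples come from the following observation. The tip of the flat orbifold $\RR^3/\ZZ_2^2$ can be replaced by a piece of a convex hypersurface, so that the three singular rays end at three conical points. This creates positive curvature and changes nothing near infinity. The singularities cannot be removed in dimension three. They can be removed in a circle bundle carrying a Gibbons-Hawking metric \cite{GH}, whose Ricci tensor is that of the base. Conformal changes then spread the positivity in a pinched way.

Several tools are borrowed. Bru\`e-Naber-Semola \cite{BNS} used a Gibbons-Hawking ansatz over the round $S^3$ to construct closed manifolds of positive Ricci curvature. The conformal deformations go back to Aubin \cite{Aubin} and Ehrlich \cite{Ehr}. Our surgery is of the kind used by Sha-Yang \cite{SY} and Anderson \cite{And}. Theorem \ref{main-III} combines a localization of the proof of the almost-Schur lemma of De Lellis-Topping \cite{DT} with Ni's entropy formula \cite{Ni-ent}.

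\subsection{Outline of paper}
Section \ref{sec-conf} contains the local deformations used throughout. Section \ref{sec-surg} creates positive Ricci curvature by surgery on a short circle, and Section \ref{sec-cone} removes conical points. The three-dimensional base is built in Section \ref{sec-base}, and the four-manifold in Section \ref{sec-GH}. Theorems \ref{main-I} and \ref{main-II} are proved in Section \ref{sec-ex}. Section \ref{sec-int}, which is independent of the others, proves Theorem \ref{main-III}. Curvature formulae are collected in Appendix \ref{app}.

On a cone with radial function $r$, we write $S=O(r^a)$ if $|\nabla^kS|\leq C_kr^{a-k}$ for all $k\geq0$ with respect to the cone metric. We call a metric \emph{quasi-positive} if $\Ric\geq0$ everywhere and $\Ric>0$ at some point.

\section{Basics of conformal deformations}\label{sec-conf}

In dimension $n\geq3$, put $P_g(w):=(n-2)\nabla^2w+(\Delta w)g$. For $w>0$, and for a function $f$ of one variable,
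\begin{align}
\Ric(w^{-2}g)&=\Ric(g)+w^{-1}P_g(w)-(n-1)w^{-2}|\nabla w|^2g,\label{conf}\\
P_g(f(u))&=f''(u)\left((n-2)\,du^2+|\nabla u|^2g\right)+f'(u)P_g(u).\label{chain}
\end{align}

\begin{lemma}\label{lemma-taper}
Given $\Lambda\geq1$, there are $A>2\Lambda$ and $c,\delta_0>0$, depending only on $n$ and $\Lambda$, with the following property. Let $f(t)=e^{-A/t}$ for $t>0$ and $f(t)=0$ for $t\leq 0$. At every point where $u$, $|\nabla u|$, $|\nabla u|^{-1}$ and $|\nabla^2u|$ are at most $\Lambda$, we have $0\leq f'(u)\leq f''(u)$ and
\begin{equation*}
\Ric\left((1+\delta f(u))^{-2}g\right)\geq\Ric(g)+c\,\delta f''(u)\,g\quad\text{for } 0<\delta\leq\delta_0.
\end{equation*}
\end{lemma}

\begin{proof}
We have $f''(t)=(A-2t)t^{-2}f'(t)$. For large $A$, this and \eqref{chain} give $f'(u)\leq f''(u)$ and $P_g(f(u))\geq\frac12\Lambda^{-2}f''(u)g$. Since $f'$ is bounded, the last term of \eqref{conf} has size at most $C\delta^2f''(u)$.
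\end{proof}

The next two lemmas are known; see \cite{Ehr} and \cite{Wraith}. We include the short proofs.

\begin{lemma}\label{lemma-spread}
Let $(N,g)$ be connected and quasi-positive, not necessarily complete, and let $Z\subset N$ be compact. There are a compact set $Z'\subset N$ and functions $w$, equal to $1$ outside $Z'$ and arbitrarily $C^2$-close to $1$, such that $\Ric(w^{-2}g)\geq0$ on $N$ and $\Ric(w^{-2}g)>0$ on $Z$.
\end{lemma}

\begin{proof}
Consider a closed coordinate ball $\{|x|\leq1\}$ with $\Ric>0$ on a compact neighbourhood $W$ of its centre. Apply Lemma \ref{lemma-taper} outside $W$ with $u=1-|x|^2$. For small $\delta$, the new metric has $\Ric>0$ on the whole open ball and is unchanged elsewhere.

Call a point reachable if it lies in the last of a finite chain of open coordinate balls, where the first is centred in $\{\Ric(g)>0\}$ and each of the others is centred in its predecessor. The reachable points form a non-empty open and closed set. Hence finitely many chains cover $Z$, and we deform on their balls in turn.
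\end{proof}

\begin{lemma}\label{lemma-round}
Suppose $\Ric(g)>0$ at $x_0$. Then $g$ can be changed in an arbitrarily small ball about $x_0$, keeping $\Ric>0$ there, so that it has constant curvature $1$ near $x_0$. Isometries fixing $x_0$ remain isometries.
\end{lemma}

\begin{proof}
In normal coordinates at $x_0$, let $g_1$ be the round metric in normal form, so that $g-g_1$ vanishes to second order. For small $\eta>0$, take a radial cut-off function $\zeta$ supported in $\{|x|<\eta\}$, equal to $1$ near $0$, with $|x||\nabla\zeta|+|x|^2|\nabla^2\zeta|\leq\eta$. A slowly varying function of $\log|x|$ will do. The Ricci tensor of $\zeta g_1+(1-\zeta)g$ on $\{|x|<\eta\}$ is within $C\eta$ of $\zeta\Ric(g_1)(x_0)+(1-\zeta)\Ric(g)(x_0)$.
\end{proof}

\section{Surgery on short circles}\label{sec-surg}

Let $n\geq4$. Let $U$ be a geodesic ball of radius $4s_0\leq1$ in the unit sphere $S^{n-1}$, let $s$ be the distance from its centre, and put $g_*:=g_{S^{n-1}}+dt^2$.

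\begin{prop}\label{prop-surg}
There is $\delta_1=\delta_1(n,s_0)>0$ such that the following holds. Let $0<\ell<\delta_1$, and let $g$ be a metric on $U\times\RR/\ell\ZZ$ with $\Ric(g)\geq0$ and $\|g-g_*\|_{C^2}<\delta_1$. Then the manifold obtained by replacing $\{s\leq s_0\}$ with $D^2\times S^{n-2}$ carries a quasi-positive metric equal to $g$ on $\{s\geq3s_0\}$.
\end{prop}

\begin{proof}
Put $k=n-2$. We first build a model of the form $d\sigma^2+a(\sigma)^2dt^2+b(\sigma)^2g_{S^k}$ which does not depend on $\ell$ or $g$. Its Ricci eigenvalues are listed in \eqref{warp}.

\emph{The outer part.} Lemma \ref{lemma-taper} applies to $u=3s_0-s$ on $\{s\geq s_0\}$, with a single $\Lambda$ for all metrics close to $g_*$. Let $w=1+\delta f(u)$. Then $w^{-2}g_*$ has the above form, and has $\Ric>0$ on $\{s_0\leq s<3s_0\}$. As $\delta\to0$, its data $(a,a',b,b')$ at $s=s_0$ tend to $(1,0,b_1,\cos s_0)$, where $b_1:=\sin s_0$.

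\emph{The inner part.} Let
\begin{equation*}
\Phi(b):=1-\frac{b_1^2}{2}\Big(\frac{b_1}{b}\Big)^{k-1}-\frac{b^2}{8}.
\end{equation*}
Then $\Phi'>0$ and $\Phi''<0$ on $(0,b_1]$, and $\Phi(b_1)>\cos^2s_0$. Let $b_0\in(0,b_1)$ be the zero of $\Phi$. Solve $b''=\Phi'(b)/2$ with $b(0)=b_0$ and $b'(0)=0$, so that $b'^2=\Phi(b)$. We follow the solution slightly beyond the first value $\sigma_1$ at which $b=b_1$. Let $a$ be a positive multiple of $b'$. Then $a'>0\geq a''$, and all the eigenvalues in \eqref{warp} equal $(k+1)/8$.

Keep $a$, and replace $b$ by the function $\tilde b$ with the same initial data and $\tilde b''=\zeta(\sigma/\tau)b''$. Here $0\leq\zeta\leq1$, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Then $0\leq\tilde b'\leq b'$ and $0\leq \tilde b''\leq b''$, and $\tilde b\to b$ in $C^1$ as $\tau\to0$. The expressions \eqref{warp} are non-increasing in $b'\geq0$ and in $b''$, and $a'b'/a=b''$ is bounded. So $\Ric>0$ persists for small $\tau$, and $\tilde b$ is constant on $[0,\tau]$.

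\emph{Joining the parts.} Fix $\tau$ and $\delta$ small. Cut the inner part at the point near $\sigma_1$ where $\tilde b$ equals the outer value, and scale $a$ so that it also matches. Since $a'/a>0$ and $b'>\cos s_0$ at $\sigma_1$, both first derivatives jump strictly downwards at the junction.

We smooth this corner as in Perelman \cite{Per}. On an interval of length $2\eta$ centred at the junction, replace both functions by the cubics that match them to first order at the endpoints. The first derivatives stay bounded and the second derivatives tend to $-\infty$ as $\eta\to0$, so $\Ric>0$ for small $\eta$. The functions are now $C^1$ and piecewise smooth. Local mollification preserves $\Ric>0$, because \eqref{warp} is affine in the second derivatives. This completes the model, which equals $w^{-2}g_*$ on $\{s\geq 3s_0/2\}$.

\emph{Adapting to $\ell$ and $g$.} For small $\ell$, replace $a|_{[0,\tau]}$ by a smooth concave function on $[\tau/2,\tau]$ which equals $\frac{2\pi}{\ell}(\sigma-\frac\tau2)$ near $\tau/2$ and equals $a$ near $\tau$. This closes the model smoothly with the product of a round sphere and a disc of non-negative curvature.

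Finally, interpolate with a fixed cut-off function from $w^{-2}g_*$ to $w^{-2}g$ on $\{3s_0/2\leq s\leq2s_0\}$. For small $\delta_1$ the Ricci curvature stays positive there. On $\{s\geq2s_0\}$ we have $\Ric(w^{-2}g)\geq0$ by Lemma \ref{lemma-taper}.
\end{proof}

\section{Regularization of conical points}\label{sec-cone}

Let $(L,\gamma_L)$ be one of the following:
\begin{itemize}
\item the unit $2$-sphere, in which case we put $\nu=1$;
\item a \emph{teardrop}, that is, a $2$-sphere with one orbifold point of order $\nu=2$, with a smooth orbifold metric of curvature at least $1$.
\end{itemize}
Put $m:=2\pi/(\nu\Area(L))$. Bishop's inequality, centred at the orbifold point if there is one, gives $m\geq1/2$. Let $Y\to L$ be the principal $\RR/2\pi\ZZ$-orbibundle of Euler number $\pm1/\nu$, with a connection $\omega_0$ whose curvature is $\pm m$ times the area form. With $r=2\sqrt{m\rho}$, consider on $(0,\infty)\times Y$ the metric
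\begin{equation}\label{cone}
g_C:=\frac m\rho\left(d\rho^2+\rho^2\gamma_L\right)+\frac\rho m\,\omega_0^2=dr^2+r^2\Big(\frac{\gamma_L}{4}+\frac{\omega_0^2}{4m^2}\Big).
\end{equation}
We call it a \emph{model cone}. The base $d\rho^2+\rho^2\gamma_L$ has non-negative curvature and $m/\rho$ is harmonic on it, so $\Ric(g_C)\geq0$ by Lemma \ref{lemma-GH}.

We use the following special case of \cite[Theorem 2.1]{CH}.

\begin{theo}\label{theo-CH}
Let $(X,\Omega_0)$ be a complete K\"ahler surface which coincides with a K\"ahler cone outside a compact set, and let $F\in C_c^\infty(X)$. Then there is a smooth function $u=O(r^{-1})$ such that $\Omega_0+i\partial\bar\partial u$ is a K\"ahler form with $(\Omega_0+i\partial\bar\partial u)^2=e^F\Omega_0^2$.
\end{theo}

\begin{lemma}\label{lemma-fill}
For each model cone there is a complete metric $g_1$ on $\RR^4$ with $\Ric(g_1)\geq0$ and $g_1=g_C+O(r^{-3})$ at infinity.
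\end{lemma}

\begin{proof}
If $\nu=1$, the cone is flat $\RR^4$. Let $\nu=2$, and put $\eta=\omega_0/2m$. Orient $L$ so that $d\eta$ is twice the area form of $\gamma_L/4$. Then $g_C$ is a K\"ahler cone, with K\"ahler form $\Omega=\frac12d(r^2\eta)=\frac i2\partial\bar\partial r^2$.

As a complex manifold, the cone is the complement of the zero section in the Hermitian holomorphic line orbibundle associated with $(Y,\omega_0)$, and the norm on this bundle is $r^{2m}$. The bundle has degree $-1/2$ and $L$ is biholomorphic to $\mathbb P(1,2)$, so the bundle is $\mathcal O(-1)$. The cone is therefore $\CC^2\setminus\{0\}$, and
\begin{equation*}
r(\tau z_1,\tau^2z_2)=\tau^{1/(2m)}r(z_1,z_2)\quad\text{for }\tau>0.
\end{equation*}

Write $\Omega^2=e^{-\phi}\Omega_E^2$, where $\Omega_E$ is the Euclidean K\"ahler form. The Ricci form of $\Omega$ is $i\partial\bar\partial\phi$, so $\phi$ is plurisubharmonic. By homogeneity,
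\begin{equation*}
\phi(\tau z_1,\tau^2z_2)=\phi(z_1,z_2)+(6-2/m)\log\tau .
\end{equation*}
Since $6-2/m>0$, the function $\phi$ tends to $-\infty$ at the origin and to $+\infty$ at infinity.

Let $\Theta$ be a smooth convex function, constant on $(-\infty,1]$ and equal to the identity on $[2,\infty)$. Then $\Theta(\phi)$ is smooth and plurisubharmonic on $\CC^2$, and equals $\phi$ outside a compact set. Take $\zeta\in C_c^\infty(\CC^2)$ equal to $1$ on $\{r^2\leq3\}$. For small $\delta>0$,
\begin{equation*}
\Omega_0:=\tfrac i2\partial\bar\partial\left(\Theta(r^2)+\delta\zeta|z|^2\right)
\end{equation*}
is a K\"ahler form on $\CC^2$ equal to $\Omega$ outside a compact set. Theorem \ref{theo-CH} gives a K\"ahler form $\Omega_1=\Omega+O(r^{-3})$ with $\Omega_1^2=e^{-\Theta(\phi)}\Omega_E^2$. Its Ricci form is $i\partial\bar\partial\Theta(\phi)\geq0$.
\end{proof}

\begin{prop}\label{prop-cap}
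Let $(N^4,g)$ be connected and quasi-positive. Suppose an end of $N$ is identified with $\{0<r\leq r_0\}$ in a model cone, and $g=g_C+O(r^2)$ as $r\to0$. Then this end can be capped off with a ball so that the resulting manifold has a smooth quasi-positive metric, equal to $g$ outside a compact set.
\end{prop}

\begin{proof}
Call a metric $h$ \emph{admissible} where $P_h(r)>2r^{-1}h$ and $|\nabla r|_h<2$. Since $P_{g_C}(r)\geq3r^{-1}g_C$, there is $r_*\leq 10^{-2}$ such that $g$ is admissible on $\{r\leq2r_*\}$. By Lemma \ref{lemma-spread}, we may also assume that $\Ric(g)>0$ on $\{r_*\leq r\leq2r_*\}$.

Let $s\ll r_*$. After a dilation of the cone, $s^4g_1=g_C+O(s^6r^{-3})$. Let $g_s$ equal $s^4g_1$ on the cap $\{r\leq s\}$ and $g$ on $\{r\geq2s\}$, and interpolate with a cut-off function of $r/s$. On $\{s/2\leq r\leq2s\}$, the scale-invariant $C^2$-norm of $g_s-g_C$ is at most $Cs^2$. So for small $s$:
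\begin{itemize}
\item $g_s$ is admissible on $\{s/2\leq r\leq r_*\}$;
\item $\Ric(g_s)\geq-Cg_s$ on $\{s\leq r\leq2s\}$, with $C$ independent of $s$;
\item $\Ric(g_s)\geq0$ elsewhere.
\end{itemize}

Let $\zeta_s$ be smooth and convex, constant on $[0,s/2]$ and equal to the identity on $[s,\infty)$. Let $\chi$ be a cut-off function equal to $1$ for $r\leq r_*$ and to $0$ for $r\geq2r_*$. Put $w=1+\eta\chi(r)\zeta_s(r)$, extended by constants. Fix $\eta\in(0,1]$ so small that $\Ric(w^{-2}g_s)>0$ on $\{r_*\leq r\leq2r_*\}$; this choice does not depend on $s$. On $\{s/2\leq r\leq r_*\}$, \eqref{conf} and \eqref{chain} give
\begin{equation*}
\Ric(w^{-2}g_s)\geq\Ric(g_s)+\Big(\frac{2\eta\zeta_s'}{wr}-12\eta^2\zeta_s'^2\Big)g_s\geq\Ric(g_s)+\frac{\eta\zeta_s'}{r}\,g_s.
\end{equation*}
The right-hand side is non-negative once $\eta/(2s)\geq C$.
\end{proof}

\section{The base orbifold}\label{sec-base}

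Let $\ZZ_2^2\subset SO(3)$ be the group of diagonal matrices. On $\RR^3/\ZZ_2^2$ put $\rho=|x|$, and let $p_i=[e_i]$ for $i=1,2,3$.

\begin{prop}\label{prop-base}
There is a space $B$, homeomorphic to $\RR^3$, which contains $\{\rho\geq1\}\subset\RR^3/\ZZ_2^2$ as the complement of a precompact set, and there is a smooth orbifold metric $\gamma$ on $B^\circ:=B\setminus\{p_1,p_2,p_3\}$, with the following properties:
\begin{enumerate}
\item (End) $\gamma$ is the given flat metric on $\{\rho>1\}$. The singular set of $B^\circ$ consists of the three rays $\{[te_i]:t>1\}$.
\item (Conical points) Near each $p_i$, $\gamma$ is a cone over a teardrop of curvature at least $1$.
\item (Curvature) $\Ric(\gamma)\geq0$, and $\gamma$ has constant curvature $1$ near a regular point $x_0$.
\item (Symmetry) Cyclic permutation of the coordinates extends to an isometry of $B$.
\end{enumerate}
\end{prop}

\begin{proof}
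\emph{The outer piece.} Remove an octahedron, and let
\begin{equation*}
E:=\{|x_1|+|x_2|+|x_3|\geq1\}/\ZZ_2^2.
\end{equation*}
Its boundary consists of two copies $T_\pm$ of an equilateral triangle $T$ with vertices $p_1,p_2,p_3$. They are distinguished by the sign of $x_1x_2x_3$ and are joined along their perimeters. Along each edge, $E$ is a flat wedge of angle $2\pi-\theta_0$, where $\theta_0=\arccos(-1/3)<\pi$ is the dihedral angle of the octahedron. Near $p_i$, $E$ is a cone over a disc with one orbifold point of order $2$.

\emph{The inner piece.} Place $T$ in $\RR^2$. Let $\ell_1,\ell_2,\ell_3$ be the signed distances to its sides, positive in the interior; their sum is constant. Choose a smooth function $\chi$ on $\RR$ with $\chi=0$ on $[1,\infty)$, $\chi''>0$ on $(-\infty,1)$ and $\chi(0)>1$. Let $c\in(0,1)$ satisfy $\chi(c)=1$. In $\RR^4$, with coordinates $(y,\sigma,z)\in\RR^2\times\RR\times\RR$, set
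\begin{equation*}
H:=\{\sigma>0,\ \Psi=0\},\qquad\Psi:=\sum_{i=1}^3\sigma\chi\Big(\frac{\ell_i(y)}{\sigma}\Big)+\frac{z^2}{\sigma}-\sigma .
\end{equation*}
Give $H$ the metric induced by $|dy|^2+\lambda^2(d\sigma^2+dz^2)$, where $\lambda>0$ is chosen below.

On $H$ we have $t_i:=\ell_i/\sigma\geq c$. If $z\neq0$ then $\partial_z\Psi\neq0$, and if $z=0$ then $\partial_\sigma\Psi=-\sum t_i\chi'(t_i)>0$. So $H$ is a smooth hypersurface. Moreover,
\begin{equation*}
\sigma\nabla^2\Psi=\sum_i\chi''(t_i)(d\ell_i-t_i\,d\sigma)^2+2\Big(dz-\frac z\sigma\,d\sigma\Big)^2\geq0 .
\end{equation*}
By the Gauss equation, $H$ has non-negative sectional curvature. Since $\sum d\ell_i=0$, the Hessian is positive definite wherever all $t_i<1$. In particular, the curvature is positive at the point $x_0$ given by $z=0$ and $\chi(t_1)=\chi(t_2)=\chi(t_3)=1/3$.

Let $K$ be the closure of $\{(y,\sigma):\sigma>0,\ \sum\chi(t_i)\leq1\}$. It is a compact convex body which meets $\{\sigma=0\}$ in the face $T$. The hypersurface $H$ is the union of the two graphs $z=\pm\sigma(1-\sum\chi(t_i))^{1/2}$ over $K\setminus T$. Attach a copy $T_\pm$ of $T$ to each graph, and identify the two perimeters. The resulting space $\overline H$ consists of two copies of $K$ glued along a disc in their boundaries. It is therefore a closed $3$-ball with boundary $T_+\cup T_-$.

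Near a point $(y_0,0,0)$ with $y_0\in T$, the terms of $\Psi$ with $\ell_i(y_0)>0$ vanish. This leaves three cases.

(a) If $y_0$ is an interior point, then $H$ is given by $z=\pm\sigma$. Near each of the two corresponding points, $\overline H$ is a flat half-space.

(b) If $y_0$ lies in the interior of the side $\{\ell_1=0\}$, then $\overline H$ is locally the product of this side with the cone over the curve
\begin{equation*}
(\ell_1,\sigma,z)=\Big(1,\ \frac1t,\ \pm\frac{\sqrt{1-\chi(t)}}{t}\Big),\qquad c\leq t\leq\infty.
\end{equation*}
Intrinsically this is a flat wedge with faces in $T_+$ and $T_-$. Its angle $\theta(\lambda)$ is the length of the radial projection of the curve to the unit sphere of $d\ell_1^2+\lambda^2(d\sigma^2+dz^2)$. The curve has finite length and lies in $\{\ell_1=1\}$, so $\theta$ is continuous and $\theta(\lambda)\leq C\lambda$. The curve runs from $(1,0,0)$ to $(1,1/c,0)$ and back, so $\theta(\lambda)\geq2\arctan(\lambda/c)$. As $\theta_0<\pi$, we can fix $\lambda$ such that $\theta(\lambda)=\theta_0$.

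(c) If $y_0$ is a vertex, then $\Psi$ is locally homogeneous about $(y_0,0,0)$. So $\overline H$ is locally a cone. Its link is a disc, made of two copies of the link of $K$ glued along a boundary arc.

\emph{Gluing.} Let $B:=\overline H\cup E$, where the triangles $T_\pm$ are identified by the isometries that respect the labels of the vertices. Since $E\cong\partial E\times[1,\infty)$, the space $B$ is homeomorphic to $\RR^3$. By (a), the metric is smooth and flat across the open faces. By (b), the total angle along each open edge is $2\pi$, so the metric is smooth and flat there too. By (c), $B$ is near $p_i$ a cone over a teardrop. This cone is a smooth orbifold of non-negative curvature away from its tip, so the teardrop has curvature at least $1$.

The construction is invariant under cyclic permutation of the indices, and this symmetry fixes $x_0$. Applying Lemma \ref{lemma-round} at $x_0$ finishes the proof.
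\end{proof}

\section{Gibbons-Hawking metrics}\label{sec-GH}

We first record the properties of the Green's functions of $(B,\gamma)$. Let $y$ be a regular point of $B^\circ$ or one of the $p_i$. Take a local fundamental solution of $-\Delta$ at $y$. If $\gamma$ is a cone near $y$, with link $L$ and radial function $\rho_y$, we take $(\Area(L)\rho_y)^{-1}$; this includes the points near which $\gamma$ is flat. After multiplication by a cut-off function, its Laplacian away from $y$ lies in $C_c^\infty(B^\circ)$.

We remove this error by minimizing the Dirichlet energy. The required Sobolev inequality holds because $B$ is locally bi-Lipschitz to $\RR^3$ and its end is that of $\RR^3/\ZZ_2^2$. The correction tends to $0$ at infinity. It has finite energy, so separation of variables shows that it is bounded near each $p_i$. We obtain a function $G_y$, which is positive and independent of the choices by the maximum principle.

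A bounded harmonic function near $p_i$ is $O(1)$ with all scale-invariant derivatives, so it contributes no flux at $p_i$. The link at infinity has area $\pi$. Green's formula and expansion in spherical harmonics therefore give
\begin{equation}\label{green}
G_y(x)=G_x(y)\ \text{ for regular }x\neq y,\qquad G_y=\frac1{\pi\rho}+O(\rho^{-2})\ \text{ as }\rho\to\infty.
\end{equation}

\begin{prop}\label{prop-ALE}
There is a smooth, complete, connected, quasi-positive manifold $(M^4,g)$ with one end, on which $g=g_0+O(r^{-6})$. Here $g_0$ is the flat metric on $\RR^4/\Gamma$, for a finite group $\Gamma\subset SO(4)$ acting freely on $S^3$.
\end{prop}

\begin{proof}
\emph{The potential.} For a large integer $N$, choose $3N$ distinct regular points $y_j$ on $\{\rho=\sqrt N\}$ forming a set invariant under the cyclic symmetry. On $B^\times:=B^\circ\setminus\{y_1,\dots,y_{3N}\}$, put
\begin{equation*}
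V:=\pi\sum_{i=1}^3G_{p_i}+2\pi\sum_{j=1}^{3N}G_{y_j}.
\end{equation*}
Call the $p_i$ and $y_j$ \emph{poles}. Near a pole $y$ with link $L$, and with $m$ as in Section \ref{sec-cone},
\begin{equation}\label{V-pole}
V=\frac m{\rho_y}\left(1+O(\rho_y)\right).
\end{equation}
Near infinity, $V$ lifts to a harmonic function on an exterior domain in $\RR^3$, invariant under $\ZZ_2^2$ and under cyclic permutations. No non-zero homogeneous harmonic polynomial of degree $1$ or $2$ has these symmetries. Hence
\begin{equation}\label{V-inf}
V=\frac q\rho\left(1+O(\rho^{-3})\right),\qquad q=3+6N.
\end{equation}

Fix a round ball $U$ of radius $4s_0\leq1$ about $x_0$, with closure in the region of constant curvature. By \eqref{green}, $V/(6\sqrt N)\to1$ pointwise near $\overline U$ as $N\to\infty$. These functions are positive and harmonic, so
\begin{equation}\label{V-const}
\frac{V}{6\sqrt N}\to1\quad\text{in }C^\infty(\overline U).
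\end{equation}

\emph{The circle bundle.} The radial rays from the poles to infinity are disjoint. Each has a tubular neighbourhood $(\RR\times D^2)/\ZZ_\nu$ in $B^\times$, with $\nu=2$ for the $p_i$ and $\nu=1$ for the $y_j$. Over it take $(\RR\times D^2\times S^1)/\ZZ_\nu$, where $\ZZ_\nu$ acts by multiplication on both $\xi\in D^2$ and $e^{i\vartheta}\in S^1$. Off the ray, the invariant function $e^{i\vartheta}(\xi/|\xi|)^{\pm1}$ trivializes this bundle. We use it to glue the bundle to the trivial bundle over the complement of the rays. The result is a principal circle orbibundle $X\to B^\times$. The isotropy groups act freely on the fibres, so $X$ is a smooth connected manifold.

The Euler number of $X$ on a small sphere about a pole is $\pm1/\nu$, and we can choose each sign freely. The closed form $*_\gamma dV$ has period $-2\pi/\nu$ on the same sphere. These spheres form a basis of $H_2(B^\times;\RR)$. For suitable signs, $X$ therefore has a connection $\omega$ with $d\omega=*_\gamma dV$. By Lemma \ref{lemma-GH}, the metric
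\begin{equation*}
g_X:=V\gamma+V^{-1}\omega^2
\end{equation*}
has non-negative Ricci curvature.

\emph{The ends of $X$.} On each end of $B^\times$ we have $\gamma=d\rho^2+\rho^2\gamma_L$ and $V=\frac m\rho(1+O(\rho^\alpha))$, where $\rho$ now denotes the radial function of that end. By \eqref{V-pole} and \eqref{V-inf}, $\alpha=1$ at a pole, while $\alpha=-3$ and $m=q$ at infinity.

Identify the bundles over the level sets of $\rho$ by radial parallel transport. Then $\omega$ becomes a family of connections $\omega_\rho$ over $L$, and $\rho\,\partial_\rho\omega_\rho=\iota_{\rho\partial_\rho}(*dV)$. This form and all its derivatives have size at most $C\rho^\alpha$ in the cylindrical metric $\rho^{-2}\gamma$. So $\omega_\rho$ converges at rate $\rho^\alpha$ to a connection $\omega_0$, whose curvature is $-m$ times the area form of $L$. Consequently $g_X=g_C+O(r^{2\alpha})$, with $g_C$ given by \eqref{cone}.

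At a pole, $g_C$ is a model cone and the error is $O(r^2)$. At infinity the error is $O(r^{-6})$ and $\gamma_L$ has curvature $1$. In that case $\frac14(\gamma_L+\omega_0^2/m^2)$ is locally the Hopf description of the unit $3$-sphere. The link at infinity is thus a closed manifold of curvature $1$, that is, a space form $S^3/\Gamma$.

\emph{Surgery and capping.} Put $\mu=6\sqrt N$. By \eqref{V-const}, in radial gauge over $U$ we have $\omega=d\vartheta+\beta$, with $\beta/\mu\to0$ smoothly as $N\to\infty$. With $t=\vartheta/\mu$,
\begin{equation*}
\mu^{-1}g_X=\frac V\mu\,\gamma+\frac\mu V\Big(dt+\frac\beta\mu\Big)^2 .
\end{equation*}
This tends to $g_*$ in $C^2$, and the period $2\pi/\mu$ of $t$ tends to $0$. Fix $N$ so large that Proposition \ref{prop-surg} applies. It gives a quasi-positive manifold with the same ends as $X$. Now apply Proposition \ref{prop-cap} at each pole in turn.
\end{proof}

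\section{Ricci-pinched metrics}\label{sec-ex}

On $(\RR^4/\Gamma,g_0)$, a radial function $v$ with $v'=-r^{-5}b(r)$ satisfies, by \eqref{chain},
\begin{equation}\label{radial}
P_{g_0}(v)=12r^{-6}b\,dr^2-r^{-5}b'\left(2dr^2+g_0\right).
\end{equation}
In particular,
\begin{equation}\label{powers}
P_{g_0}(r^{-4})=48r^{-6}dr^2,\qquad P_{g_0}(r^{-5})=5r^{-7}\left(14dr^2+g_0\right).
\end{equation}

\begin{prop}\label{prop-4d}
The manifold $M^4$ of Proposition \ref{prop-ALE} carries:
\begin{enumerate}
\item a metric $\hat g$ with $\Ric(\hat g)>0$, equal to $(1+\delta r^{-5})^{-2}g_0$ near infinity for some $\delta>0$;
\item a quasi-positive metric equal to a constant multiple of $g_0$ near infinity.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{powers}, there is $r_1\geq1$ such that $P_g(r^{-5})\geq4r^{-7}g$ on $\{r\geq r_1\}$. By Lemma \ref{lemma-spread}, we may assume that $\Ric(g)>0$ on $M\setminus\{r>r_1\}$, at the cost of replacing $4$ by $3$. Let $v$ be a smooth function on $M$ equal to $r^{-5}$ on $\{r\geq r_1\}$. Fix $\delta>0$ small. By \eqref{conf}, the conformal factor $(1+\delta v)^{-2}$ keeps the Ricci curvature positive on $M\setminus\{r>r_1\}$, and increases it by at least $2\delta r^{-7}g$ on $\{r\geq r_1\}$.

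For large $r_2$, interpolate from $g$ to $g_0$ on $\{r_2\leq r\leq2r_2\}$. The resulting metric $g'$ has $\Ric(g')\geq-Cr_2^{-8}g'$ on this annulus, and is flat beyond it. The same conformal factor increases its Ricci curvature by at least $\delta r^{-7}g'$ on $\{r\geq r_2\}$. So $\hat g:=(1+\delta v)^{-2}g'$ proves (1) when $r_2$ is large.

For (2), change $v$ on $\{r\geq3r_2\}$ by setting $v'=-r^{-5}b$ with $b=5\zeta(r)/r$. Here $\zeta$ is a non-increasing cut-off function, equal to $1$ for $r\leq3r_2$ and to $0$ for $r\geq4r_2$. Then $v$ is positive, and constant near infinity. Since $-b'\geq b/r$, \eqref{radial} gives $P_{g_0}(v)\geq r^{-6}b\,g_0$, whereas $|\nabla v|^2\leq5r^{-11}b$. By \eqref{conf}, the Ricci curvature stays non-negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-I}]
By \eqref{conf} and \eqref{powers}, all eigenvalues of $\Ric(\hat g)$ are comparable to $r^{-7}$ near infinity. They are positive everywhere, so $\hat g$ is Ricci-pinched. It has bounded curvature and $\AVR(\hat g)>0$. This proves the case $n=4$.

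Let $n=4+k$ with $k\geq1$. Write $\R=\R_{\hat g}$, and let $\varphi$ be the solution of $\Delta_{\hat g}\varphi=-\R$ which decays at infinity. Since $\R=O(r^{-7})$ and $\hat g=g_0+O(r^{-5})$, the usual expansion of a Newtonian potential gives $\varphi=\alpha r^{-2}+O(r^{-3})$ for a constant $\alpha$. Thus $d\varphi^2=4\alpha^2r^{-6}dr^2+O(r^{-7})$. By \eqref{powers}, there is a smooth function $v$ on $M$, equal to a multiple of $r^{-4}$ near infinity, such that
\begin{equation*}
P_{\hat g}(v)=\frac{k(k+2)}2\,d\varphi^2+O(r^{-7}).
\end{equation*}

For small $t>0$ put $h_t:=(1+t^2v)^{-2}\hat g$. Recall that $\R$ is positive and comparable to $r^{-7}$ near infinity, and note that $\langle\nabla v,\nabla\varphi\rangle=O(r^{-8})$. It follows that, on all of $M$,
\begin{equation*}
\Big|\Ric(h_t)-\frac{k(k+2)}2t^2d\varphi^2-\Ric(\hat g)\Big|_{\hat g}\leq Ct^2\R,\qquad|\Delta_{h_t}\varphi+\R|\leq Ct^2\R .
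\end{equation*}
Consider on $M\times\RR^k$ the metric
\begin{equation*}
g_t:=e^{-kt\varphi}h_t+e^{2t\varphi}g_{\RR^k}.
\end{equation*}
By Lemma \ref{lemma-prod}, its Ricci tensor is block diagonal. The block tangent to $M$ differs from $\Ric(\hat g)$ by at most $Ct\R$. The eigenvalue on $\RR^k$ differs from $t\R$ by at most $Ct^2\R$. For a fixed small $t$, all eigenvalues of $\Ric(g_t)$ therefore lie between two positive multiples of $\R$.

The functions $\varphi$ and $v$ are bounded with all their derivatives. So $g_t$ has bounded curvature and is uniformly equivalent to $\hat g+g_{\RR^k}$. In particular, it is complete and $\AVR(g_t)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-II}]
We first find, for each $n\geq4$, a complete quasi-positive manifold $(M^n,g)$ with property (3). For $n=4$ this is Proposition \ref{prop-4d}(2). Given an example in dimension $n$, make it round on a small ball by Lemma \ref{lemma-round}, take the product with a short circle, and apply Proposition \ref{prop-surg}. This gives an example in dimension $n+1$.

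Let $r$ be the radial function of the factor $\RR^4/\Gamma$ on the end $\{r\geq r_1\}$. By Lemma \ref{lemma-spread}, we may assume that $\Ric(g)>0$ on $M\setminus\{r>r_1\}$, and that $g$ is the given flat metric on $\{r\geq r_2-1\}$ for some $r_2>r_1+1$. Let $u$ be a smooth function on $M$ equal to $r_2-r$ on the end. Apply Lemma \ref{lemma-taper} on $\{r_1\leq r\leq r_2\}$.

For small $\delta$, the metric $\tilde g=(1+\delta f(u))^{-2}g$ has positive Ricci curvature on $M\setminus\{r\geq r_2\}$ and equals $g$ on $\{r\geq r_2\}$. On $\{r_2-1\leq r\leq r_2\}$, where $g$ is flat,
\begin{equation*}
|\Rm(\tilde g)|\leq C\delta\left(f''(u)+f'(u)\right)\leq2C\delta f''(u),\qquad\Ric(\tilde g)\geq c\,\delta f''(u)\,g.
\end{equation*}
Hence $\Ric(\tilde g)\geq c'|\Rm(\tilde g)|\,\tilde g$ there, for some $c'>0$. After decreasing $c'$, this holds on the rest of $M$ by compactness. Property (1) follows.
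\end{proof}

\section{Integral estimates and rigidity}\label{sec-int}

In this section $(M^n,g)$ is complete, connected and non-compact, and satisfies \eqref{pinch} with $\frac1{2(n-1)}<\ep\leq\frac1n$. (If $\ep>\frac1n$, taking the trace gives $\R_g=0$.) Put
\begin{equation*}
A:=\Ric(g)-\frac{\R_g}{2(n-1)}g,\qquad a:=\tr A=\frac{n-2}{2(n-1)}\R_g,\qquad T:=a\,g-A.
\end{equation*}
By the Bianchi identity, $T=\frac12\R_g\,g-\Ric(g)$ is divergence-free. The pinching condition reads
\begin{equation*}
A\geq\frac\sigma n\,a\,g\geq0,\qquad\sigma:=\frac{n(2(n-1)\ep-1)}{n-2}\in(0,1].
\end{equation*}
The eigenvalues of $A$ then lie in $[0,(1-\sigma/2)a]$. Hence $0\leq T\leq a\,g$ and $|A|\leq\theta a$, where $\theta:=\sqrt{1-\sigma/2}<1$. We write $V(x,r)=\vol B(x,r)$. Constants $C$ depend only on $n$ and on a positive lower bound for $\sigma$.

\begin{lemma}[Reverse H\"older inequality]\label{lemma-RH}
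For all $x\in M$ and $r>0$,
\begin{equation*}
\Big(\fint_{B(x,r)}a^2\Big)^{1/2}\leq C\fint_{B(x,2r)}a .
\end{equation*}
\end{lemma}

\begin{proof}
Let $\eta\geq0$ be Lipschitz with compact support, and let $\mu>0$. Put $f=\eta a$ and $\phi=(\mu-\Delta)^{-1}f$. With $L^2$-norms, the spectral theorem gives $\|\Delta\phi\|\leq\|f\|$ and $\|\nabla\phi\|\leq\mu^{-1/2}\|f\|$. Since $\Ric\geq0$ and $C_c^\infty(M)$ is a core for $\Delta$, Bochner's formula gives $\|\nabla^2\phi\|\leq\|\Delta\phi\|$. Testing $\operatorname{div}T=0$ against $\eta\nabla\phi$ yields
\begin{equation*}
-\int f\Delta\phi=-\int\eta\langle A,\nabla^2\phi\rangle+\int T(\nabla\eta,\nabla\phi).
\end{equation*}
As $-\Delta\phi=f-\mu\phi$, we obtain
\begin{equation}\label{L2}
(1-\theta)\|f\|^2\leq\langle f,\mu(\mu-\Delta)^{-1}f\rangle+\mu^{-1/2}\|a\nabla\eta\|\,\|f\|.
\end{equation}

Let $r\leq s<s'\leq2r$. Choose $\eta\leq1$ equal to $1$ on $B(x,s)$, vanishing outside $B(x,s')$, with $|\nabla\eta|\leq(s'-s)^{-1}$. Choose $\mu^{-1/2}=(1-\theta)(s'-s)/4$. For $\lambda\geq0$ we have $\frac\mu{\mu+\lambda}\leq\frac{1-\theta}2+Ce^{-\lambda/\mu}$. The heat kernel upper bound of Li-Yau \cite{LY} and the Bishop-Gromov inequality give
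\begin{equation*}
\langle f,e^{\Delta/\mu}f\rangle\leq C(r\sqrt\mu)^nV(x,r)^{-1}\|f\|_{L^1}^2.
\end{equation*}
Inserting these in \eqref{L2}, we find
\begin{equation*}
\int_{B(x,s)}a^2\leq\frac12\int_{B(x,s')}a^2+\frac C{V(x,r)}\Big(\frac r{s'-s}\Big)^n\Big(\int_{B(x,2r)}a\Big)^2 .
\end{equation*}
Iterating along the radii $s_j=2r-(3/4)^{j/n}r$, $j\geq0$, proves the lemma.
\end{proof}

\begin{lemma}[Quadratic decay in $L^2$]\label{lemma-decay}
For all $x\in M$ and $r>0$,
\begin{equation*}
\Big(\fint_{B(x,r)}a^2\Big)^{1/2}\leq\frac C{r^2}.
\end{equation*}
\end{lemma}

\begin{proof}
By Lemma \ref{lemma-RH}, it suffices to bound $m(y,s):=s^2\fint_{B(y,s)}a$. Since $M$ is non-compact, there is a point $z$ with $d(y,z)=2s$. Along a unit speed geodesic from $z$, let $\ell$ be the smaller of $3s$ and the distance to the cut point. Let $j(t)^{n-1}$ be the volume density in polar coordinates, and put $\zeta(t)=\min(t,\ell-t)$.

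On $(0,\ell)$ we have $(n-1)j''\leq-\Ric(\partial_t,\partial_t)\,j$. So $j$ is positive and concave, and hence $\zeta|j'|\leq j$. Integration by parts gives
\begin{equation*}
\int_0^\ell\zeta^2\Ric(\partial_t,\partial_t)j^{n-1}\leq(n-1)\int_0^\ell(\zeta^2j^{n-2})'j'\leq n(n-1)\int_0^\ell j^{n-1}.
\end{equation*}
By pinching, $a\leq(n-1)\Ric(\partial_t,\partial_t)$. Therefore $\int_{B(z,3s)}\zeta^2a\leq CV(y,s)$.

Let $\tau\in(0,1)$. On $B(y,s)$ we have $\ell\geq t\geq s$, so $\zeta<\tau s$ implies $t>(1-\tau)\ell$. Since $j/t$ is non-increasing, the set $\{\zeta<\tau s\}\cap B(y,s)$ has volume at most $n\tau V(z,3s)$. On this set we use the Cauchy-Schwarz inequality and Lemma \ref{lemma-RH}. Altogether,
\begin{equation*}
m(y,s)\leq C\tau^{-2}+C\tau^{1/2}m(y,2s).
\end{equation*}

Let $m_*<\infty$ be the supremum of $m(y,s)$ over the pairs with $d(x,y)+4s\leq4r$. For such a pair, $B(y,2s)$ is covered by at most $C$ balls $B(y_i,s/2)$ with $y_i\in B(y,2s)$, and each $(y_i,s/2)$ is again such a pair. So $m(y,2s)\leq Cm_*$, and $m_*\leq C\tau^{-2}+C\tau^{1/2}m_*$. Choosing $\tau$ small gives $m(x,r)\leq m_*\leq C$.
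\end{proof}

Fix $o\in M$, let $d=d(o,\cdot)$, and let $h_t$ be the heat kernel based at $o$. We use the standard estimates \cite{LY,SC}
\begin{equation}\label{gauss}
\frac{e^{-d^2/3t}}{CV(o,\sqrt t)}\leq h_t,\qquad h_t+t|\partial_th_t|\leq\frac{Ce^{-d^2/5t}}{V(o,\sqrt t)},\qquad\frac{|\nabla h_t|^2}{h_t}\leq\partial_th_t+\frac n{2t}h_t .
\end{equation}
Write $h_t=(4\pi t)^{-n/2}e^{-\psi}$, and set
\begin{equation*}
Q:=\nabla^2\log h_t+\frac g{2t},\qquad e(t)^2:=t^2\int_M|Q|^2h_t,\qquad\mathcal E(t_0):=\sup_{t\geq t_0}\int_t^{2t}e(s)^2\,\frac{ds}s .
\end{equation*}

\begin{lemma}\label{lemma-entropy}
We have $\mathcal E\leq C(n)$. If $\AVR(g)>0$, then $\mathcal E(t_0)\to0$ as $t_0\to\infty$.
\end{lemma}

\begin{proof}
Let
\begin{equation*}
w:=\left(t(2\Delta\psi-|\nabla\psi|^2)+\psi-n\right)h_t=-2t\,\partial_th_t+t\frac{|\nabla h_t|^2}{h_t}+(\psi-n)h_t .
\end{equation*}
Ni's pointwise identity \cite{Ni-ent} is
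\begin{equation*}
(\partial_t-\Delta)w=-2t\left(|Q|^2+\Ric(\nabla\psi,\nabla\psi)\right)h_t.
\end{equation*}
By \eqref{gauss}, $w$ is integrable, locally uniformly in $t$, and $W(t):=\int_Mw$ differs from $\log(t^{-n/2}V(o,\sqrt t))$ by at most $C(n)$. Integrate the identity against cut-off functions which tend to $1$ and whose Laplacians tend uniformly to $0$; these exist by \cite[Theorem 6.33]{CC}. We find that $W$ is non-increasing and that
\begin{equation*}
2\int_t^{2t}e(s)^2\,\frac{ds}s\leq W(t)-W(2t).
\end{equation*}
The right-hand side is at most $C(n)$. If $\AVR(g)>0$, then $W$ is bounded below, so the right-hand side tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-III}]
We assume that $M$ is non-compact and show that $a\equiv0$. This suffices, since $\Ric\geq0$.

\emph{Case (i).} Since $V(o,r)\leq Cr^4$, Lemma \ref{lemma-decay} gives $a\in L^2(M)$. Let $\eta\to1$ in \eqref{L2}, with $\mu$ fixed, to obtain
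\begin{equation*}
(1-\theta)\|a\|^2\leq\langle a,\mu(\mu-\Delta)^{-1}a\rangle.
\end{equation*}
As $\mu\to0$, the operator $\mu(\mu-\Delta)^{-1}$ converges strongly to the projection onto the $L^2$-kernel of $\Delta$. This kernel is trivial because $M$ has infinite volume. Thus $a\equiv0$.

\emph{Cases (ii) and (iii).} Suppose $a\not\equiv0$, and put $H(t):=\int_Ma\,h_t>0$. Summing over dyadic annuli, Lemma \ref{lemma-decay} and \eqref{gauss} give $H(t)\leq C/t$. They also justify differentiating under the integral. By the last inequality in \eqref{gauss}, $t^{n/2}H(t)$ is non-decreasing.

Cover $M$ by the balls $B_i=B(x_i,\sqrt t)$ centred at a maximal $\sqrt t$-separated set. The doubled balls $2B_i$ have bounded overlap, and $V(o,\sqrt t)\leq(1+d(x_i)/\sqrt t)^n\vol B_i$. Applying Lemma \ref{lemma-RH} on each $B_i$ and using \eqref{gauss}, we get
\begin{equation}\label{weighted}
\Big(\int_Ma^2h_t\Big)^{1/2}\leq\sum_i\Big(\int_{B_i}a^2h_t\Big)^{1/2}\leq\frac C{V(o,\sqrt t)}\sum_ie^{-d(x_i)^2/11t}\int_{2B_i}a\leq CH(4t).
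\end{equation}

Write $T=(1-\frac\sigma n)a\,g-A'$, where $A'\geq0$ and $\tr A'=(1-\sigma)a$. We have
\begin{equation*}
\nabla^2h_t=\Big(Q-\frac g{2t}\Big)h_t+\frac{dh_t\otimes dh_t}{h_t}\geq-\Big(|Q|+\frac1{2t}\Big)h_t\,g .
\end{equation*}
Test $\operatorname{div}T=0$ against $\eta\nabla h_t$ and let $\eta\to1$. The term containing $\nabla\eta$ tends to $0$ by \eqref{gauss} and Lemma \ref{lemma-decay}. With $\kappa:=\frac{1-\sigma}{1-\sigma/n}\leq1$, and using \eqref{weighted}, we obtain for almost every $t$
\begin{equation*}
tH'(t)\geq-\frac\kappa2H(t)-C\kappa\,e(t)H(4t).
\end{equation*}
Therefore $F(t):=t^{3/4}H(t)$ satisfies
\begin{equation}\label{ode}
tF'(t)\geq\frac14F(t)-C\kappa\,e(t)F(4t),\qquad0<F(t)\leq Ct^{-1/4}.
\end{equation}

In particular $I:=\int_{t_0}^\infty F\,\frac{dt}t$ is positive and finite for each $t_0>0$. Since $t^{n/2}H$ is non-decreasing, we have $F(4s)\leq C\int_{8t}^{16t}F(s')\frac{ds'}{s'}$ for $s\in[t,2t]$. Summing over $t=2^it_0$, $i\geq0$, gives
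\begin{equation*}
\int_{t_0}^\infty e(t)F(4t)\,\frac{dt}t\leq C\,\mathcal E(t_0)^{1/2}I.
\end{equation*}
Integrating \eqref{ode} against $dt/t$, we conclude that
\begin{equation*}
0>-F(t_0)\geq\Big(\frac14-C\kappa\,\mathcal E(t_0)^{1/2}\Big)I .
\end{equation*}

In case (ii), this contradicts Lemma \ref{lemma-entropy} for large $t_0$. In case (iii), the constant $C$ and the bound on $\mathcal E$ depend only on $n$ once $\sigma\geq1/2$, while $\kappa\to0$ as $\ep\to1/n$. We again reach a contradiction if $\ep_n$ is close enough to $1/n$.
\end{proof}

\appendix
\section{Curvature formulae}\label{app}

The Ricci eigenvalues of $d\sigma^2+a(\sigma)^2dt^2+b(\sigma)^2g_{S^k}$ in the directions of the three factors are
\begin{equation}\label{warp}
-\frac{a''}a-k\frac{b''}b,\qquad-\frac{a''}a-k\frac{a'b'}{ab},\qquad-\frac{b''}b-\frac{a'b'}{ab}+(k-1)\frac{1-b'^2}{b^2}.
\end{equation}

The next lemma is classical when the base is flat \cite{GH}; compare \cite{BNS} for a round base.

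\begin{lemma}\label{lemma-GH}
Let $V>0$ be harmonic on an oriented Riemannian $3$-orbifold with metric $\gamma$. Let $\omega$ be a connection on a circle orbibundle over it with $d\omega=*_\gamma dV$. Then the Ricci tensor of $V\gamma+V^{-1}\omega^2$ is the pull-back of $\Ric(\gamma)$.
\end{lemma}

\begin{proof}
Write $V=e^{-2u}$, $\bar g=e^{-2u}\gamma$, $\phi=e^u$ and $F=d\omega$. Let $e$ be the unit vertical vector, and let $Y,Z$ be horizontal. The Ricci tensor of $\bar g+\phi^2\omega^2$ is given by
\begin{gather*}
\Ric(e,e)=-\frac{\Delta_{\bar g}\phi}\phi+\frac{\phi^2}2|F|^2_{\bar g},\qquad\Ric(e,Y)=\pm\frac1{2\phi^2}\,d^*_{\bar g}(\phi^3F)(Y),\\
\Ric(Y,Z)=\Ric(\bar g)(Y,Z)-\frac{\bar\nabla^2\phi(Y,Z)}\phi-\frac{\phi^2}2\langle\iota_YF,\iota_ZF\rangle_{\bar g}.
\end{gather*}
With respect to $\gamma$, harmonicity of $V$ means $\Delta u=2|du|^2$. The vertical component equals $e^{2u}(-\Delta u+2|du|^2)=0$. The mixed component vanishes because $*_{\bar g}(\phi^3F)=V^{-2}dV$ is closed. The three horizontal terms are
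\begin{align*}
\Ric(\bar g)&=\Ric(\gamma)+\nabla^2u+du^2+(\Delta u-|du|^2)\gamma,\\
\phi^{-1}\bar\nabla^2\phi&=\nabla^2u+3du^2-|du|^2\gamma,\\
\tfrac12\phi^2\langle\iota_\cdot F,\iota_\cdot F\rangle_{\bar g}&=2|du|^2\gamma-2du^2 .
\end{align*}
Subtracting the last two from the first leaves $\Ric(\gamma)$.
\end{proof}

\begin{lemma}\label{lemma-prod}
Let $\psi$ be a function on $(M^4,h)$, and let $g=e^{-k\psi}h+e^{2\psi}g_{\RR^k}$. Then $\Ric(g)$ has no mixed components, and
\begin{equation*}
\Ric(g)|_{TM}=\Ric(h)+\frac k2(\Delta_h\psi)h-\frac{k(k+2)}2d\psi^2,\qquad\Ric(g)|_{T\RR^k}=-e^{k\psi}(\Delta_h\psi)\,g|_{T\RR^k}.
\end{equation*}
\end{lemma}

\begin{proof}
The metric is a warped product over $\bar g=e^{-k\psi}h$. Its two blocks are $\Ric(\bar g)-ke^{-\psi}\bar\nabla^2e^\psi$ and $-(\Delta_{\bar g}\psi+k|d\psi|^2_{\bar g})g$. With respect to $h$,
\begin{align*}
\Ric(\bar g)&=\Ric(h)+k\nabla^2\psi+\tfrac{k^2}2d\psi^2+\tfrac k2\left(\Delta\psi-k|d\psi|^2\right)h,\\
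e^{-\psi}\bar\nabla^2e^\psi&=\nabla^2\psi+(k+1)d\psi^2-\tfrac k2|d\psi|^2h,\\
\Delta_{\bar g}\psi&=e^{k\psi}\left(\Delta\psi-k|d\psi|^2\right).
\end{align*}
Substituting these gives the result.
\end{proof}

\begin{thebibliography}{DLSST26}

\bibitem[And92]{And} M.~T. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. \textbf{68} (1992), 67--82.

\bibitem[Aub70]{Aubin} T.~Aubin, \emph{M\'etriques riemanniennes et courbure}, J. Differential Geom. \textbf{4} (1970), 383--424.

\bibitem[BNS25]{BNS} E.~Bru\`e, A.~Naber, and D.~Semola, \emph{Compact manifolds with unbounded nilpotent fundamental groups and positive Ricci curvature}, arXiv:2504.09603.

\bibitem[CC96]{CC} J.~Cheeger and T.~H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. (2) \textbf{144} (1996), 189--237.

\bibitem[Che23]{Cheng} L.~Cheng, \emph{On locally conformally flat manifolds with positive pinched Ricci curvature}, preprint (2023).

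\bibitem[CH13]{CH} R.~J. Conlon and H.-J. Hein, \emph{Asymptotically conical Calabi-Yau manifolds, I}, Duke Math. J. \textbf{162} (2013), 2855--2902; arXiv:1205.6347.

\bibitem[DT12]{DT} C.~De Lellis and P.~M. Topping, \emph{Almost-Schur lemma}, Calc. Var. Partial Differential Equations \textbf{43} (2012), 347--354.

\bibitem[DJ26]{DJ} Y.~Deng and R.~Ji, \emph{Complete K\"ahler manifolds with pinched Ricci curvature}, arXiv:2610.40419.

\bibitem[DLSST26]{DLSST} A.~Deruelle, M.-C. Lee, F.~Schulze, M.~Simon, and P.~M. Topping, \emph{PIC1 pinched manifolds are flat or compact}, arXiv:2603.22086.

\bibitem[DSS22]{DSS-3d} A.~Deruelle, F.~Schulze, and M.~Simon, \emph{Initial stability estimates for Ricci flow and three dimensional Ricci-pinched manifolds}, arXiv:2203.15313.

\bibitem[DSS24]{DSS} A.~Deruelle, F.~Schulze, and M.~Simon, \emph{On the Hamilton-Lott conjecture in higher dimensions}, arXiv preprint (March 2024).

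\bibitem[Ehr76]{Ehr} P.~Ehrlich, \emph{Metric deformations of curvature. I. Local convex deformations}, Geom. Dedicata \textbf{5} (1976), 1--23.

\bibitem[GH78]{GH} G.~W. Gibbons and S.~W. Hawking, \emph{Gravitational multi-instantons}, Phys. Lett. B \textbf{78} (1978), 430--432.

\bibitem[LT22]{LT} M.-C. Lee and P.~M. Topping, \emph{Three-manifolds with non-negatively pinched Ricci curvature}, arXiv:2204.00504.

\bibitem[LY86]{LY} P.~Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

\bibitem[LN26]{LN} G.~Liu and L.~Ni, \emph{Ricci pinching on complete K\"ahler manifolds}, arXiv:2610.16563.

\bibitem[Lot19]{Lott} J.~Lott, \emph{On 3-manifolds with pointwise pinched nonnegative Ricci curvature}, arXiv:1908.04715.

\bibitem[Ni04]{Ni-ent} L.~Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. \textbf{14} (2004), 87--100.

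\bibitem[Ni05]{Ni-anc} L.~Ni, \emph{Ancient solutions to K\"ahler-Ricci flow}, Math. Res. Lett. \textbf{12} (2005), 633--653.

\bibitem[Ni25]{Ni-prob} L.~Ni, \emph{Is a complete Riemannian manifold with positively pinched Ricci curvature compact}, arXiv:2510.10279.

\bibitem[Per97]{Per} G.~Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, Comparison Geometry, MSRI Publ., vol.~30, 1997, pp.~157--163.

\bibitem[SC92]{SC} L.~Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. \textbf{36} (1992), 417--450.

\bibitem[SY91]{SY} J.-P. Sha and D.~Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. \textbf{33} (1991), 127--137.

\bibitem[Wra02]{Wraith} D.~J. Wraith, \emph{Deforming Ricci positive metrics}, Tokyo J. Math. \textbf{25} (2002), 181--189.

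\end{thebibliography}
\end{document}
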